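# Ohm's law and extended states for the random orthogonal network in dimension $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The random orthogonal network is a disordered quantum model on $\mathbb Z^d$, of symmetry class D, in which each site scatters a wave by an independent Haar orthogonal matrix. We prove that for $d\ge3$ and any number of channels it is a metal at zero energy. The Landauer conductance of a sample of side $L$ is self-averaging and of exact order $L^{d-2}$, and the zero-energy eigenvectors are spread over the whole volume. The proofs rest on an exact identity between wave intensities and occupation measures of random walks in Dirichlet environment, and on Sabot's method of time reversal along flows of small energy.

## 1. Introduction

Disordered quantum systems in dimension $d\ge3$ are expected to have a metallic phase. In this phase the eigenfunctions fill the sample, and the conductance of a cube of side $L$ follows Ohm's law, that is, it has order $L^{d-2}$. Deriving this from a microscopic model is an old problem. Quantum diffusion is known in weak coupling limits [11] and for band matrices whose width grows with the volume [24]. A quasi-diffusive phase is known for a supersymmetric sigma model [10], which is related to reinforced walks [20]. A recent preprint [17] announces absolutely continuous spectrum for the Anderson model at small disorder. That is a statement on the spectral type, which does not determine the order of the conductance. We know of no published proof of Ohm's law for a quantum model on $\mathbb Z^d$ with fixed range and fixed, static, i.i.d. disorder.

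Network models [8], also called random quantum walks, are unitary counterparts of the Anderson model. On $\mathbb Z^d$, their rigorous theory mainly concerns localization [2, 14, 15]. Networks with real scattering matrices belong to class D. They describe quasiparticles in superconductors without time-reversal or spin symmetry, for which low temperature transport takes place at energy zero. A "thermal metal" is predicted in this class [22, 5], and simulations of the planar network with independent random signs show no localized phase at all [9]. In class C, certain averages can be expressed through classical walks [13, 3], and Cardy [7] suggested that such correspondences could lead to a proof of extended states.

In this paper we establish the metallic phase of the class D network with Haar scattering matrices, in every dimension $d\ge3$ and with no small parameter. We first show that the intensities of a scattering state have exactly the law of the occupation measure of a random walk in Dirichlet environment (RWDE) with weight $1/2$ per channel. We have not found this identity in the literature. We then use the key idea of Sabot [19], which originates in [18]: since the time reversal of a Dirichlet environment is again Dirichlet, ratios of the invariant measure can be written as products along a flow and estimated through the energy of that flow. This yields the lower bound on the conductance, the extended states, and the local estimates from which the upper bound follows by induction on scales.

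## 2. Statement of the results

Fix $d\ge3$ and $n\ge1$. Join each site of $\mathbb Z^d$ to each of its neighbors by $n$ parallel directed edges, called channels. A channel $e$ goes from its tail $\underline e$ to its head $\overline e$. For a function $\psi$ on channels, let $\psi_x^{\rm in},\psi_x^{\rm out}\in\mathbb R^{2dn}$ be its restrictions to the channels entering and leaving $x$. Let $(O_x)$ be independent Haar distributed elements of $O(2dn)$. The network is the unitary operator $U$ defined by
$$(U\psi)^{\rm out}_x=O_x\psi_x^{\rm in}.$$
The spectral parameter $e^{iE}$ corresponds to the energy $E$. We write $U_N$ for the same operator on the torus $(\mathbb Z/N\mathbb Z)^d$, $N\ge3$.

For $L\ge3$, consider the sample $V_L=\{1,\dots,L\}\times(\mathbb Z/L\mathbb Z)^{d-1}$ with all the channels touching it. Collapse the layer $x_1=0$ to a vertex $A$ and the layer $x_1=L+1$ to a vertex $B$. Given amplitudes $v$ on the channels leaving $A$ and zero amplitudes on those leaving $B$, the equations
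$$\psi_x^{\rm out}=O_x\psi_x^{\rm in},\qquad x\in V_L,$$
have a.s. a unique solution (Lemma 1). Its restriction to the channels entering $B$ is a linear function $\mathbf tv$ of $v$. The Landauer conductance at zero energy is
$$g_L=\operatorname{tr}(\mathbf t^{T}\mathbf t).$$

**Theorem 1.** *Let $d\ge3$ and $n\ge1$.*

*(i) For all $L\ge3$,*
$$\mathbb P\big(g_L\le nL^{d-2}/120\big)\le2\exp(-nL^{d-2}/8).$$

*(ii) There is $C=C(d,n)$ such that, for all $L\ge3$,*
$$\mathbb E g_L\le CL^{d-2},\qquad\operatorname{Var}g_L\le CL^{d-7/4}.$$

*In particular, $g_L/\mathbb Eg_L\to1$ in mean square, and*
$$0<\liminf_{L\to\infty} L^{2-d}\,\mathbb Eg_L\le\limsup_{L\to\infty} L^{2-d}\,\mathbb Eg_L<\infty .$$

The second result describes the states at this energy. Set
$$\kappa=n(2d-1)\ge5 .$$

**Theorem 2.** *Let $d\ge3$, $n\ge1$ and $1\le p<\kappa$.*

*(i) The event $\mathcal A_N$ that $1$ is an eigenvalue of $U_N$ has probability $1/2$. On this event the eigenvalue is a.s. simple, and its unit eigenvector $\varphi$ satisfies*
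$$\sup_N\ \mathbb E\big[(N^d|\varphi^{\rm out}_0|^2)^p\,\big|\,\mathcal A_N\big]<\infty .$$
*In particular, $\mathbb E[\sum_e\varphi_e^4\mid\mathcal A_N]\le CN^{-d}$.*

*(ii) Almost surely, $U\psi=\psi$ has a real solution on $\mathbb Z^d$ such that the averages of $|\psi_x^{\rm out}|^2$ over the cubes $[-R,R]^d$ tend to $1$ and those of $|\psi_x^{\rm out}|^{2p}$ stay bounded.*

*(iii) The density of states of $U$, that is, the mean spectral measure of a channel, has a continuous density on the circle. Its value at $E=0$ is at least $1/(2\pi)$.*

**Remark 1.** The bound $CN^{-d}$ in (i) has the smallest order possible for a unit vector. By (iii), the energy $0$ lies in the bulk of the spectrum.

**Remark 2.** We do not prove that $L^{2-d}\mathbb Eg_L$ converges. The conductance and eigenvector estimates concern the energy $0$, and we make no claim on the spectral type of $U$.

## 3. Proof of Theorem 1(i)

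Graphs are directed and may have parallel edges. For a function $\theta$ on edges we put
$$\operatorname{div}\theta(x)=\sum_{\underline e=x}\theta_e-\sum_{\overline e=x}\theta_e .$$
Given positive weights $(\beta_e)$, let $(W_e)$ be independent Gamma variables with shapes $\beta_e$ and scale $1$, and set
$$W_x=\sum_{\underline e=x}W_e,\qquad\omega_e=W_e/W_{\underline e}.$$
Then $\omega$ is the Dirichlet environment with weights $\beta$, and it is independent of the sums $(W_x)$. We denote the law of $W$ by $\mathbb P^\beta$, and that of the Markov chain with transition probabilities $\omega$ by $P_x^\omega$. When no weights are specified, they all equal $1/2$.

We use the following property ([18, Lemma 1]; see also [21, Section 3]). It extends to parallel edges by subdividing them.

**Time reversal.** *Let the graph be finite and strongly connected, with $\operatorname{div}\beta=0$. Let $\pi$ be an invariant measure of $\omega$, and set $\check\omega_e=\pi(\underline e)\omega_e/\pi(\overline e)$. Then the vectors $(\check\omega_e)_{\overline e=x}$ are independent and Dirichlet distributed, with parameters $(\beta_e)_{\overline e=x}$.*

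A *network* is a finite strongly connected graph in which each vertex $x$ has the same number $n_x$ of incoming and outgoing edges. Write its vertex set as $V\cup\{\partial\}$, and call the edges leaving $\partial$ inputs. Each $x\in V$ carries an independent Haar matrix $O_x\in O(n_x)$. Given real amplitudes $v$ on the inputs and $\lambda\in(0,1]$, consider the equations
$$\psi_e=v_e\quad(\underline e=\partial),\qquad\psi^{\rm out}_x=\lambda O_x\psi^{\rm in}_x\quad(x\in V).\tag{3.1}$$
Their classical counterpart is
$$z_e=v_e^2\quad(\underline e=\partial),\qquad z_e=\lambda^2\pi(\underline e)\,\omega_e\quad(\underline e\in V),\qquad\pi(x)=\sum_{\overline e=x}z_e.\tag{3.2}$$
This system has a unique solution, because the chain is eventually absorbed at $\partial$. For $\lambda=1$, $z_e$ is the mean number of crossings of $e$ before absorption when a mass $v_a^2$ is injected along each input $a$.

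**Lemma 1.** *Almost surely, (3.1) has a unique solution for every $v$. For fixed $v$,*
$$(\psi_e)_{\underline e\in V}\overset{\rm law}=(\sigma_e\sqrt{z_e})_{\underline e\in V},$$
*where $\omega$ is the Dirichlet environment with weights $1/2$ and the $\sigma_e$ are independent uniform signs, independent of $\omega$.*

We prove Lemma 1 in Section 4. It gives a lower bound valid on any network with vertex set $V\cup\{A,B\}$. Define the conductance $g$ between $A$ and $B$ as in Section 2. Let $\mathcal C$ be the electrical conductance between $A$ and $B$ when each edge is replaced by a unit resistor.

**Proposition 1.** *For every such network and every $\varepsilon>0$,*
$$\mathbb P(g\le\varepsilon\mathcal C)\le2(16\,\mathrm e\,\varepsilon)^{\mathcal C/8}.$$

For $V_L$ we have $\mathcal C=2nL^{d-1}/(L+1)\ge nL^{d-2}$. Since $16\mathrm e^2<120$, Theorem 1(i) follows with $\varepsilon=1/120$.

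*Proof of Proposition 1.* We first pass to the RWDE, then apply time reversal to weights modified by a flow, and finally estimate the cost of the modification. The last two steps follow the strategy of [18].

*Step 1.* Let $v$ have independent $\mathcal N(0,1/2)$ entries on the edges leaving $A$, independent of $O$. The $v_a^2$ are Gamma variables of shape $1/2$. By Lemma 1, applied with $A$ and $B$ merged into $\partial$, $|\mathbf tv|^2$ has the law of
$$J=\sum_{\underline a=A}W_a\,P^\omega_{\overline a}(\text{hit $B$ before $A$}).$$
Since $\mathbb E[|\mathbf tv|^2\mid O]=g/2$, Jensen's and Markov's inequalities, applied conditionally on $O$, give
$$\mathbb Eg=2\mathbb EJ,\qquad\operatorname{Var}g\le4\operatorname{Var}J,\qquad\mathbb P(g\le s)\le2\,\mathbb P(J\le s).\tag{3.3}$$

*Step 2.* Let $h$ be the electrical potential with $h(A)=1/4$ and $h(B)=0$. Put $\theta_e=h(\underline e)-h(\overline e)$ and $\gamma=\mathcal C/4$. Then
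$$|\theta_e|\le\tfrac14,\qquad\operatorname{div}\theta=\gamma(\mathbf 1_A-\mathbf 1_B),\qquad\sum_e\theta_e^2=\mathcal C/16 .$$
Take $\beta=\frac12+\theta$ and add an edge $e_*$ from $B$ to $A$ with weight $\gamma$. This edge does not affect $J$, and it makes the weights divergence free.

The probability that the chain started at $A$ first returns to $A$ through $e_*$ equals $\check\omega_{e_*}$. Hence $J\ge W_A\check\omega_{e_*}$. Write $\beta_A$ for the shape of $W_A$. By time reversal, $\check\omega_{e_*}$ has law $\mathrm{Beta}(\gamma,\beta_A-\gamma)$, and it is independent of $W_A$. The product is therefore a Gamma variable of shape $\gamma$, so
$$\mathbb P^\beta(J\le s)\le\frac{s^\gamma}{\Gamma(\gamma+1)}\le\Big(\frac{\mathrm es}\gamma\Big)^\gamma .$$

*Step 3.* For the variables $W_e$ on the original edges,
$$\mathbb E^\beta\Big[\Big(\frac{d\mathbb P}{d\mathbb P^\beta}\Big)^2\Big]=\prod_e\frac{\Gamma(\frac12+\theta_e)\Gamma(\frac12-\theta_e)}{\Gamma(\frac12)^2}=\prod_e\frac1{\cos(\pi\theta_e)}\le\prod_e2^{8\theta_e^2}=4^\gamma .$$
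We used that $-t^{-2}\ln\cos(\pi t)$ increases on $(0,1/4]$. By Cauchy–Schwarz, $\mathbb P(J\le s)\le(4\mathrm es/\gamma)^{\gamma/2}$. Take $s=\varepsilon\mathcal C$ and use (3.3). ∎

## 4. Proof of Lemma 1

We count the solutions of (3.1) by a formula of Kac–Rice type. The mean of the signed Jacobian can be computed, and uniqueness of the solution allows us to drop the absolute value.

*Step 1.* The determinant of the linear system (3.1) is a real analytic function on $\prod_xO(n_x)$. The network has an Euler tour. Choose each $O_x$ to be a signed permutation that sends every incoming edge to its successor in the tour. Since the tour passes through $\partial$, the system is then triangular with determinant $1$. By choosing the signs, we obtain such a point in each connected component of the group. So the determinant is a.s. nonzero.

*Step 2.* Let $V'$ be the set of vertices of $V$ that can be reached, without passing through $\partial$, from an input $a$ with $v_a\ne0$. Both $\psi$ and $z$ vanish on the edges leaving $V\setminus V'$. Let
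$$\mathcal S=\prod_{x\in V'}S^{n_x-1},$$
with its uniform probability $\mu$. The coordinates of $u_x$ are indexed by the edges leaving $x$. Let $\mathcal S_0$ be the open set of full measure on which no coordinate vanishes.

For $u\in\mathcal S_0$, solve (3.2) with $\omega_e=u_e^2$. The numbers $\pi(x)$, $x\in V'$, are positive and depend smoothly on $u$. Define $\psi(u)$ to be $v$ on the inputs, $0$ on the edges leaving $V\setminus V'$, and
$$\psi_e(u)=\lambda\sqrt{\pi(\underline e)}\,u_e\qquad(\underline e\in V').$$
Then $\psi_e(u)^2=z_e$, so $a_x(u)=\psi_x^{\rm in}(u)/\sqrt{\pi(x)}$ is a unit vector. This defines a smooth map $a:\mathcal S_0\to\mathcal S$. The function $\psi(u)$ solves (3.1) if and only if
$$O\,a(u)=u,\qquad O=(O_x)_{x\in V'}.\tag{4.1}$$
As $\psi(u)$ determines $u$, Step 1 shows that (4.1) has a.s. at most one solution.

*Step 3.* We claim that, for every Borel set $\mathcal B\subset\mathcal S_0$,
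$$\mathbb P\big(\text{(4.1) has a solution in }\mathcal B\big)=\int_{\mathcal B}\mathbb E_u\big|\det\big(I-O\,da(u)\big)\big|\,\mu(du).\tag{4.2}$$
Here the determinant is taken on $T_u\mathcal S$, and $\mathbb E_u$ is the uniform average over $\{O:Oa(u)=u\}$.

Equip $\mathcal G=\prod_{V'}O(n_x)$ with the metric $\frac12\operatorname{tr}X^TX$. For fixed $a$, the map $O\mapsto Oa$ is a Riemannian submersion onto $\mathcal S$. Its fibers are translates of $\mathcal H=\prod_{V'}O(n_x-1)$, so $\operatorname{vol}\mathcal G=\operatorname{vol}\mathcal S\cdot\operatorname{vol}\mathcal H$. Locally in $u$, the matrices satisfying (4.1) can be written $O=k(u)Rk'(u)$, with $R\in\mathcal H$ and smooth maps $k,k'$ into $\mathcal G$.

Variations of $R$ are sent isometrically onto the tangent vectors $X$ with $Xa(u)=0$. Differentiating (4.1) shows that a variation $\xi$ of $u$ is sent to a vector $X$ with
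$$Xa(u)=\xi-O\,da(u)\xi .$$
So the Jacobian of $(u,R)\mapsto O$ is $|\det(I-O\,da(u))|$, and the area formula gives (4.2).

*Step 4.* Choose an orthonormal basis in each factor of $T_u\mathcal S$. Changing the sign of one basis vector is an orthogonal map that fixes $u$. Composing $O$ with it preserves $\mathbb E_u$ and changes the sign of one row of the matrix $O\,da(u)$. Therefore each nonempty principal minor of this matrix has mean zero, and
$$\mathbb E_u\det(I-O\,da(u))=1 .$$
The left side of (4.2) is thus at least $\mu(\mathcal B)$. The same holds for $\mathcal S_0\setminus\mathcal B$, and the two events are a.s. disjoint, so both inequalities are equalities.

Hence a.s. $\psi=\psi(u)$, where $u$ has law $\mu$. The squared coordinates of a uniform point on a sphere are Dirichlet with parameters $1/2$, and their signs are independent, uniform and independent of the squares. This proves the lemma. ∎

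## 5. Proof of Theorem 1(ii)

We work with the RWDE on $V=V_L$, with $A$ and $B$ merged into $\partial$. Let $z,\pi$ solve (3.2) with $\lambda=1$ and $v_a^2=W_a$ on *all* inputs. Then $\pi(\partial)=W_\partial$, the measure $\pi$ is invariant for $\omega$, and $\operatorname{div}z=0$. Constants depend only on $d$ and $n$, and distances are $\ell^\infty$ distances on the cylinder.

The plan is to bound the variance of the current in a box by an energy, and to bound this energy by the variances at the same and smaller scales. The first bound uses a spectral gap inequality, as in [12]. The second is a finite volume form of the $H_{-1}$ estimate for divergence-free drifts (cf. [16]). We start with two lemmas.

Let $l_*=\lceil\log_2L\rceil$. By repeated halving, choose nested partitions $\mathcal P_0,\dots,\mathcal P_{l_*}$ of $V$ such that $\mathcal P_l$ consists of boxes with sides in $[2^{l-1},2^l]$ and $\mathcal P_{l_*}=\{V\}$. Let $P^+$ be the parent of $P$, with $V^+=V$. For a function $w$ on $V\cup\{\partial\}$, put $|\nabla w|(x)=\max_{y\sim x}|w(y)-w(x)|$. For a function $\nu$ on $V$, put $\nu(P)=\sum_{x\in P}\nu(x)$. The first lemma is a weighted multiscale Poincaré inequality (cf. [1]).

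**Lemma 2.** *Suppose that $w(\partial)=0$. For positive weights $(y_x)$, set $\|w\|_y^2=\sum_{x\in V}y_x^{-2}|\nabla w|(x)^2$.*

*(i) For every $\nu$,*
$$\Big|\sum_x\nu(x)w(x)\Big|\le C\|w\|_y\sum_l2^{l(1-d)}\Big(\sum_{P\in\mathcal P_l}\nu(P)^2\sum_{x\in P^+}y_x^2\Big)^{1/2}.$$

*(ii) If $K\subset V$ has $r$ points and $y_x=(r+\operatorname{dist}(x,K))^{1/100}$, then $\min_Kw\le Cr^{-1/7}\|w\|_y$.*

*Proof.* Let $w_P$ be the mean of $w$ on $P$. For $P\in\mathcal P_l$ with $l<l_*$, the $\ell^1$ Poincaré inequality gives
$$|w_P-w_{P^+}|\le C2^{l(1-d)}\sum_{x\in P^+}|\nabla w|(x).$$
Since $w(\partial)=0$, the same bound with $l=l_*$ holds for $|w_V|$. Write $w(x)$ as a telescoping sum over the boxes containing $x$, and apply Cauchy–Schwarz at each level. This gives (i).

For (ii), let $\nu$ be the uniform probability on $K$. Then $\sum_{P\in\mathcal P_l}\nu(P)^2\le\min(1,2^{ld}/r)$, and $y\le C(r2^l)^{0.01}$ on $P^+$ whenever $P$ meets $K$. The sum over $l$ in (i) is at most
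$$Cr^{0.01}\sum_l2^{l(1.01-d/2)}\min(1,2^{ld}/r)^{1/2}\le Cr^{0.01+1.01/d-1/2}\le Cr^{-1/7}.\qquad∎$$

The second lemma surrounds each site by a surface on which $z$ is neither very large nor very small. Fix an integer $r_0$. We may assume $L>2r_0+2$, since $g_L\le nL^{d-1}$. For $2\le r\le r_0$, let $S_r(x)$ be the surface of the cube of radius $r$ around $x$, in which all sites outside $V$ are replaced by $\partial$. It is a connected set. Define
$$b(y)=\max\Big(\pi(y),\frac1{\pi(y)},\max_{\underline e=y}\frac1{\omega_e}\Big),\qquad Y_x=\min_{2\le r\le r_0}\ \max_{y\in S_r(x)\cap V}b(y)+\sum_aW_a,$$
where $a$ runs over the inputs whose head is within distance $r_0$ of $x$. Note that $Y_x\ge1$.

**Lemma 3.** *For every $M$, one can choose $r_0$ so that $\sup_{L,x}\mathbb EY_x^M<\infty$.*

The proof uses the flow identity of [19]. The idea of gaining moments by enlarging a box appears in [6].

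*Proof.* Put $q_e=z_e/\pi(\underline e)$ and $\check q_e=z_e/\pi(\overline e)$, with $\pi(\partial)$ replaced by $1$ in both definitions. The family $q$ consists of independent Dirichlet vectors at the sites of $V$ and independent Gamma variables at $\partial$. By time reversal and the independence of $W_\partial$ and $\omega$, the same is true of $\check q$, with heads in place of tails. For every $\theta$,
$$\prod_{x\in V}\pi(x)^{\operatorname{div}\theta(x)}=\prod_e\check q_e^{\,\theta_e}\prod_eq_e^{-\theta_e}.\tag{5.1}$$
Let $\Psi=\Gamma'/\Gamma$. If $|\xi_e|\le1/4$ for all $e$, the Gamma and Dirichlet integrals and Taylor's formula give
$$\ln\mathbb E\prod_eq_e^{\xi_e}=\Psi(\tfrac12)\sum_e\xi_e-\Psi(nd)\sum_{\underline e\in V}\xi_e+O\Big(\sum_e\xi_e^2\Big),$$
and likewise for $\check q$ with $\overline e\in V$. So for $|\theta_e|\le1/8$, Cauchy–Schwarz bounds the mean of (5.1) by
$$\exp\Big(\Psi(nd)\sum_{x\in V}\operatorname{div}\theta(x)+C\sum_e\theta_e^2\Big).$$

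Let $K\subset V$, and let $h$ be the electrical potential equal to $1$ on $K$ and $0$ at $\partial$. Its energy $\mathcal C(K)$ is at most $C|K|$, and at least $c|K|^{2/7}$ by Lemma 2(ii). The flow $\theta_e=(h(\underline e)-h(\overline e))/8$ has zero divergence on $V\setminus K$, and nonnegative divergence on $K$ with total $\mathcal C(K)/8$. Applying the last bound to $\pm\theta$, we obtain for $t\ge1$
$$\mathbb P(\pi>t\text{ on }K)+\mathbb P(\pi<1/t\text{ on }K)\le2\mathrm e^{C|K|}\,t^{-c|K|^{2/7}}.$$
By independence, the probability that every site of $K$ has an outgoing edge with $\omega_e<1/t$ is at most $(Ct^{-1/2})^{|K|}$.

If the first term of $Y_x$ exceeds $t$, then $b>t$ at $r_0-1$ distinct sites within distance $r_0$ of $x$. For at least a third of them, the same one of the three terms defining $b$ exceeds $t$. A union bound gives a tail $C(r_0)\,t^{-cr_0^{2/7}}$, with $c$ independent of $r_0$. The second term of $Y_x$ has all moments. ∎

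We fix $M$ large enough, depending only on $d$, for the finitely many uses below, and then fix $r_0$.

*Step 1: local bounds.* Let $S_x$ be a surface attaining the minimum in $Y_x$, and let $I_x$ be the set of sites of $V$ strictly inside it. Let $T_x\ge1$ be the largest quenched mean exit time from $\{y\in V:\operatorname{dist}(x,y)<r_0\}$.

For the RWDE on $\mathbb Z^d$ with weight $\alpha$ in each direction, the Green function of the walk killed outside a fixed finite set has finite moments of all orders less than $(4d-2)\alpha$ ([23]; [21, Proposition 1]). Grouping parallel channels gives $\alpha=n/2$, so this exponent is $\kappa\ge5$. Hence $\|T_x\|_{9/2}\le C$.

The total flux $z$ entering $I_x$ is at most $CY_x$. If $G_{I_x}$ is the Green function killed outside $I_x$, then $\pi(x)=\sum_ez_eG_{I_x}(\overline e,x)$, the sum running over the edges that enter $I_x$. Since $G_{I_x}(\cdot,x)\le G_{I_x}(x,x)\le T_x$, we get
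$$\pi(x)\le CY_xT_x,\qquad\pi(x)\,P^\omega_x(\text{hit $S_x$ before returning to $x$})\le CY_x.\tag{5.2}$$
In particular, $\|z_e\|_4\le C$ for all $e$.

Let $j(x)$ be the total flux on the channels from $x$ to $x+e_1$, minus that on the channels from $x+e_1$ to $x$. Fix $Q\in\mathcal P_i$ and put $k=2^i$. Then
$$j(Q)=\sum_ez_ef_e,$$
where $f_e=\pm1$ on the channels just described with $x\in Q$, and $f_e=0$ elsewhere. By time reversal, the law of $z$ is unchanged when each channel is exchanged with an opposite one. Hence $\mathbb Ej(Q)=0$.

Let $\chi(x)$ be the quenched mean of the sum of $f$ along the walk from $x$ to $\partial$, with $\chi(\partial)=0$. Define
$$\delta_e=f_e+\chi(\overline e)-\chi(\underline e),\qquad\mathcal E=\sum_ez_e\delta_e^2,\qquad D=\sum_ez_ef_e^2 .$$
We have $\|D\|_4\le Ck^d$ and
$$\sum_{\underline e=x}z_e\delta_e=0\qquad(x\in V).\tag{5.3}$$
Let $\mathcal E_x$ be the part of $\mathcal E$ coming from edges whose tail is in $V$ and within distance $r_0$ of $x$. Thus $\sum_x\mathcal E_x\le C\mathcal E$. Let $Q'$ be the $(r_0+1)$-neighborhood of $Q$ in $V$, and set
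$$\mathcal E^*=\mathcal E+\sum_{x\in Q'}T_x^2 .$$

Two adjacent points of $S_x$ are joined by an edge with tail in $V$ and $z_e\ge Y_x^{-2}$. This bounds the oscillation of $\chi$ on $S_x$. Stopping the walk when it hits $S_x$, we deduce
$$\operatorname*{osc}_{I_x\cup S_x}\chi\le CY_x\mathcal E_x^{1/2}+CT_x\mathbf 1_{Q'}(x),\qquad\text{hence}\qquad\|\chi\|_Y^2\le C\mathcal E^*.\tag{5.4}$$
If $\underline e=x$, stopping the walk from $\overline e$ on $\{x\}\cup S_x$ gives
$$|\delta_e|\le2T_x\mathbf 1_{Q'}(x)+P^\omega_{\overline e}(\text{hit $S_x$ before $x$})\operatorname*{osc}_{I_x\cup S_x}\chi .$$
Together with (5.2) and (5.4), this yields
$$z_e|\delta_e|\le CY_x^2\mathcal E_x^{1/2}+CY_xT_x^2\mathbf 1_{Q'}(x).\tag{5.5}$$
The same bound holds for an input $e$ with head $x$, because then $z_e\le Y_x$ and $\partial\in S_x$.

*Step 2: from variances to the energy.* Set
$$m_l=1+\max_{P\in\mathcal P_l}\mathbb E\,j(P)^2,\qquad a_l=2^{l(9/8-d)}m_l^{1/2},\qquad\bar a_i=\sum_{l\le i}a_l\ge1 .$$
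We claim that
$$\mathbb E\,\mathcal E^*\le Ck^d\,\bar a_i^{\,2},\qquad\|\mathcal E^*\|_{3/2}\le Ck^{d+2}.\tag{5.6}$$

Since $\operatorname{div}z=0$, we have $\sum_ez_e(\chi(\overline e)^2-\chi(\underline e)^2)=0$. Combined with (5.3), this gives
$$\mathcal E=D+2\sum_ez_ef_e\chi(\overline e)=D+2\sum_{x\in Q}j(x)\chi(x)+2\sum_{f_e=1}z_e(\delta_e-1).$$
The last term is at most $2D+\mathcal E/2$. Apply Lemma 2(i) with $\nu=j\mathbf 1_Q$ and $y=Y$, and use (5.4). We obtain
$$\mathcal E^*\le C\Big(D+\sum_{x\in Q'}T_x^2+H^2\Big),\qquad H=\sum_l2^{l(1-d)}\Big(\sum_{P\in\mathcal P_l}j(P\cap Q)^2\sum_{x\in P^+}Y_x^2\Big)^{1/2}.$$
For $l\le i$, only boxes $P\subset Q$ contribute, and the double sum has at most $Ck^d$ terms. For $l>i$, a single box contributes, and $P\cap Q=Q$.

For $P\in\mathcal P_l$ we have $\|j(P)\|_4\le C2^{ld}$. Therefore, for any $x$,
$$\mathbb E[j(P)^2Y_x^2]\le2^{l/4}m_l+C2^{2ld}\,\mathbb E[Y_x^4;\,Y_x>2^{l/8}]^{1/2}\le C2^{l/4}m_l .$$
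By Minkowski's inequality and $d\ge3$,
$$\|H\|_2\le Ck^{d/2}\sum_{l\le i}a_l+Ck^{1/8}m_i^{1/2}\sum_{l>i}2^{l(1-d/2)}\le Ck^{d/2}\bar a_i .$$
The same computation with the bound $\|j(P)^2Y_x^2\|_{3/2}\le C2^{2ld}$ gives $\|H\|_3\le Ck^{1+d/2}$. This proves (5.6).

*Step 3: removing the weights.* We now show that
$$\mathbb E\sum_ez_e^2\delta_e^2\le Ck^{d+1/4}\,\bar a_i^{\,2}.\tag{5.7}$$
Since $\mathbb E[Y_x^2T_x^4]\le C$, by (5.5) and (5.6) it suffices to prove
$$\mathbb E\sum_xY_x^4\mathcal E_x\le Ck^{1/4}\,\mathbb E\,\mathcal E^*+C.\tag{5.8}$$

Put $R=(r_0+1)k^{20d}$. Let $Y_*$ be the maximum of $Y_x$ over the sites within distance $2R$ of $Q$, of which there are at most $Ck^{20d^2}$. These sites contribute at most
$$C\,\mathbb E[Y_*^4\mathcal E]\le Ck^{1/4}\mathbb E\,\mathcal E+C\|\mathcal E\|_{3/2}\,\mathbb E[Y_*^{12};\,Y_*>k^{1/16}]^{1/3}.$$
The last term is bounded, by (5.6) and Lemma 3.

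For the remaining sites, let $r\ge R$ be an integer such that some site is at distance more than $2r$ from $Q$. Set
$$s_r=\max_{\operatorname{dist}(x,Q)\ge r}|\chi(x)|,\qquad Z=\max_x\frac{Y_x}{(k+\operatorname{dist}(x,Q))^{1/100}} .$$
Summing $M$-th moments over $x$ shows that $\|Z\|_{12}\le C$.

The function $\chi$ is $\omega$-harmonic at distance at least $2$ from $Q$, and it vanishes at $\partial$. Suppose $s_r>0$. By the maximum principle, for one choice of sign the set $\{\pm\chi\ge s_r\}$ contains a path going from distance at least $r$ to distance at most $1$ from $Q$. It thus contains a set $K$ of $r$ sites within distance $r$ of $Q$. The weights of Lemma 2(ii) satisfy $Y_x\le2Zy_x$, so (5.4) gives
$$s_r\le Cr^{-1/7}Z(\mathcal E^*)^{1/2}.\tag{5.9}$$

Let $\Phi$ be a convex function with $\Phi'(t)=\max(-s_r,\min(t,s_r))$. By $\operatorname{div}z=0$ and (5.3),
$$\sum_ez_e\Big[\Phi(\chi(\overline e))-\Phi(\chi(\underline e))-\Phi'(\chi(\underline e))\big(\chi(\overline e)-\chi(\underline e)\big)\Big]=\sum_ez_ef_e\Phi'(\chi(\underline e))\le s_rD .$$
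All the brackets are nonnegative. The bracket equals $\delta_e^2/2$ for each edge counted in some $\mathcal E_x$ with $\operatorname{dist}(x,Q)>2r$. Using (5.9), we get
$$\sum_{2r<\operatorname{dist}(x,Q)\le4r}Y_x^4\mathcal E_x\le CZ^4r^{0.04}s_rD\le Cr^{-1/10}Z^5(\mathcal E^*)^{1/2}D .$$
By Hölder's inequality with exponents $12/5$, $3$ and $4$, the mean of the right side is at most $Cr^{-1/10}k^{2d}$. The sum of these bounds over $r=R,2R,4R,\dots$ is at most $C$. This proves (5.8).

*Step 4: induction on scales.* The variables $\ln W_e$ are i.i.d. with a log-concave density. This law satisfies a Poincaré inequality [4], which tensorizes. Thus, for smooth square integrable $F$,
$$\operatorname{Var}F\le C\,\mathbb E\sum_e\Big(W_e\frac{\partial F}{\partial W_e}\Big)^2.\tag{5.10}$$

We have $j(Q)=\sum_{\underline a=\partial}W_a(f_a+\chi(\overline a))$. A variation $d\omega$ of the environment on $V$ changes this quantity by $\sum_{\underline e\in V}\pi(\underline e)(f_e+\chi(\overline e))\,d\omega_e$. It follows that, for all $e$,
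$$W_e\,\frac{\partial j(Q)}{\partial W_e}=z_e\delta_e .$$
Since $j(Q)$ is centered, (5.7) and (5.10) give $m_i\le Ck^{d+1/4}\bar a_i^{\,2}$. Consequently,
$$a_i\le Ck^{5/4-d/2}\,\bar a_i\le C_12^{-i/4}\,\bar a_i .$$
Choose $i_0$ with $C_12^{-i_0/4}\le1/2$. For $i\le i_0$, the quantity $\bar a_i$ is bounded because $m_l\le C2^{2ld}$. For $i>i_0$, we have $\bar a_i\le\bar a_{i-1}/(1-C_12^{-i/4})$. The infinite product of these factors converges, so $\bar a_i\le C$ uniformly in $i$ and $L$.

Finally, take $Q=V$, and let $h(x)=P_x^\omega(\text{hit $B$ before $A$})$, with $h(A)=0$ and $h(B)=1$. Then $\chi(x)=Lh(x)-(x_1-1)$ on $V$, and $\delta_e=L(h(\overline e)-h(\underline e))$. After its first step, $h$ evaluated along the walk is a martingale. By orthogonality of its increments,
$$\mathcal E=L^2(J+J'),$$
where $J'$ is defined as $J$ with $A$ and $B$ exchanged. By (5.6), $\mathbb EJ\le CL^{d-2}$.

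In the same way as for $j(Q)$, we have $W_e\,\partial J/\partial W_e=z_e^A\delta_e/L$, where $z^A\le z$ is the flux produced by the inputs at $A$ alone. So (5.7) and (5.10) give $\operatorname{Var}J\le CL^{d-7/4}$. The result now follows from (3.3). ∎

## 6. Proof of Theorem 2

We use two results of Sabot on the RWDE in dimension $d\ge3$, which we state for weight $n/2$ in each direction and $1\le p<\kappa$.

- The invariant probability $\pi_N$ on the torus satisfies $\sup_N\mathbb E[(N^d\pi_N(0))^p]<\infty$ ([19, Lemma 1]).
- The Green function on $\mathbb Z^d$ satisfies $\mathbb E[G^\omega(0,0)^p]<\infty$ ([18]).

Fix a channel $e_0$ of the torus and insert a vertex $\partial$ in its middle. This gives a network with one input and one output. Let $\psi$ solve (3.1) with $v=1$, and let $s$ be its output amplitude. We regard $\psi$ as a function on the channels of the torus, with $\psi_{e_0}=1$. Then
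$$(1-\lambda U_N)\psi=(1-s)\mathbf 1_{e_0}.\tag{6.1}$$

*Proof of (i).* Take $\lambda=1$. A solution of $U_N\varphi=\varphi$ solves (3.1) with input and output both equal to $\varphi_{e_0}$. By uniqueness, the eigenspace is a.s. spanned by $\psi$ if $s=1$, and trivial otherwise.

The classical output flux is $1$. So by Lemma 1, $s$ is a uniform sign, independent of $(\psi_e^2)$. Moreover, $z_e$ is the mean number of crossings of $e$ between two successive crossings of $e_0$, which is proportional to $\pi_N(\underline e)\omega_e$. Hence, conditionally on $\mathcal A_N$, the vector $(|\varphi_x^{\rm out}|^2)_x$ has the law of $\pi_N$. The first result quoted above concludes the proof, the last assertion being the case $p=2$. ∎

*Proof of (ii).* The multiplicity of the eigenvalue $1$ is odd exactly when $\det(-U_N)=-1$. Up to a null set, $\mathcal A_N$ is therefore the event that $\prod_x\det O_x$ has a prescribed sign. This event is independent of every proper subfamily of $(O_x)$.

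Condition on $\mathcal A_N$, give $\varphi$ a uniform global sign, and extend $(O,N^{d/2}\varphi)$ periodically. These laws are translation invariant, and they are tight by (i). Let $(O,\psi)$ be a subsequential limit. It is stationary, its first marginal is the product Haar measure, and $U\psi=\psi$. By (i), $\mathbb E|\psi_0^{\rm out}|^{2p}<\infty$, and uniform integrability gives $\mathbb E|\psi_0^{\rm out}|^2=1$.

By the ergodic theorem, the cube averages of $|\psi_x^{\rm out}|^{2p}$ and $|\psi_x^{\rm out}|^2$ converge a.s. to finite limits. Call the second limit $\rho$. Then $\mathbb E[\rho\mid O]$ is a shift invariant function of $O$, so it equals $1$ a.s. For almost every $O$ there is thus a solution with both limits finite and $\rho>0$. We divide it by $\sqrt\rho$. ∎

*Proof of (iii).* Take $\lambda<1$. Start the walk at $\overline{e_0}$. Let $\tau$ be the first step at which it crosses $e_0$, and let $c_t$ be the annealed probability that its $t$-th step crosses $e_0$. By Lemma 1, $s$ has the law of $\sigma\sqrt\zeta$, where $\zeta=E^\omega[\lambda^{2\tau}]<1$ and $\sigma$ is an independent uniform sign. By (6.1) and the renewal identity,
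$$\mathbb E\big\langle\mathbf 1_{e_0},(1-\lambda U_N)^{-1}\mathbf 1_{e_0}\big\rangle=\mathbb E\frac1{1-\sigma\sqrt\zeta}=\mathbb E\frac1{1-\zeta}=1+\sum_{t\ge1}c_t\lambda^{2t}.$$
On both sides, each Taylor coefficient equals its value on $\mathbb Z^d$ once $N$ is large. So the density of states of $U$ has vanishing odd Fourier coefficients, and its coefficients of order $\pm2t$ equal $c_t$, computed on $\mathbb Z^d$.

By the second result quoted above, $\sum_tc_t\le\mathbb EG^\omega(0,0)<\infty$. The density is therefore the continuous function
$$E\longmapsto\frac1{2\pi}\Big(1+2\sum_{t\ge1}c_t\cos2tE\Big),$$
whose value at $E=0$ is at least $1/(2\pi)$. ∎
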